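\documentclass[a4paper,12pt]{article}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Or}{\mathcal{O}}
\newcommand{\Op}{\mathcal{O}_{*}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\F}{\mathcal{F}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\numberwithin{equation}{section}

\title{Bulk universality for Wilson loops\\ in lattice gauge theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the local eigenvalue statistics of Wilson loop matrices in ${\rm U}(N)$ and ${\rm SU}(N)$ lattice gauge theory in the 't Hooft limit. For every loop which traverses some edge exactly once, the correlations in the bulk are given by the sine kernel, with an error $\Or(N^{-1/2})$. This holds in every dimension, at every coupling, and uniformly in the volume. The limiting eigenvalue densities are H\"older continuous with exponent $1/3$ and analytic where they are positive, and for long loops the bulk is the whole circle. The main step is to show that, up to an exponentially small relative error, each link contains an independent Brownian factor whose duration does not depend on $N$. We treat (i) the Wilson action, (ii) gauge fields coupled to massive staggered quarks, and (iii) loops smeared by the Wilson flow.
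\end{abstract}

\section{Introduction}

Let $\Lambda$ be a finite box in $\Z^d$, $d\geq2$, or a discrete torus with sides of length at least $3$. Let $E$ be its set of edges, each with a fixed orientation, and let $G_N$ be ${\rm U}(N)$ or ${\rm SU}(N)$. A gauge field assigns a link matrix $U_e\in G_N$ to each $e\in E$, and $U_e^{-1}$ to the reversed edge. The Wilson loop matrix of a closed path $\gamma=e_1e_2\cdots e_n$ is
\begin{equation}
U_\gamma=U_{e_1}U_{e_2}\cdots U_{e_n}.
\end{equation}
Lattice Yang--Mills theory with inverse 't Hooft coupling $\beta\in\R$ is the probability measure
\begin{equation}\label{eq:YM}
\frac1Z e^{\beta S(U)}\prod_{e\in E}dU_e,\qquad S(U)=N\sum_{p}\re\Tr U_p,
\end{equation}
where the sum runs over the plaquettes of $\Lambda$ and $dU_e$ is the Haar measure. We are interested in the eigenvalues $e^{i\theta_1},\ldots,e^{i\theta_N}$ of $U_\gamma$ as $N\to\infty$. If $\beta=0$ and $\gamma$ is a simple loop, then $U_\gamma$ is Haar distributed, and on the scale $1/N$ its eigenvalues form the sine process. The bulk universality problem asks whether this remains true for $\beta\neq0$.

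In two dimensions there are exact formulas. With free boundary conditions, a plaquette follows the Gross--Witten model \cite{GrossWitten}, which is a unitary one-matrix model; see \cite{Poplavskyi} for bulk universality in such models. In the continuum theory, a simple loop in the plane is a Brownian motion on the group. Durhuus and Olesen \cite{DurhuusOlesen} found that its spectral gap closes at a critical area, in a cubic root cusp. Local limits for the corresponding Brownian bridge were obtained in \cite{LiechtyWang}. Narayanan and Neuberger \cite{NN1,NN2} observed a similar transition numerically for smeared loops in dimensions three and four, and proposed that it belongs to the same universality class.

For $d\geq3$, no exact solution is available. The large $N$ limits of traces of Wilson loops are understood for small $|\beta|$, through the work of Chatterjee \cite{Chatterjee}, Jafarov \cite{Jafarov}, and Shen, Zhu and Zhu \cite{ShenZhuZhu}. Figalli and Guionnet \cite{FigalliGuionnet} proved local universality for a fixed number of weakly interacting Hermitian matrices. We are not aware of an earlier result on the local statistics of Wilson loops in dimension $d\geq3$. Here we solve the bulk universality problem for all $d$, all $\beta$, and all simple loops.

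We will use only one property of \eqref{eq:YM}. View the elements of $G=G_N^E$, of its Lie algebra $\g$, and of their complexifications $G^\C$ and $\g^\C$ as block diagonal matrices. We write $\|\cdot\|$ for the operator norm and $\|\cdot\|_1$ for the trace norm, and we set
\begin{equation}
\ell(g)=\max\{\log\|g\|,\log\|g^{-1}\|\},\qquad \Omega_r=\{g\in G^\C:\ell(g)<r\}.
\end{equation}
Note that $\ell(gg')\leq\ell(g)+\ell(g')$ and $\ell(e^X)\leq\|X\|$. The bilinear form $\langle X,Y\rangle=-N\Tr(XY)$ on $\g^\C$ restricts to an inner product on $\g$. With $(X_a)$ an orthonormal basis of $\g$, define
\begin{equation}
\partial_Xf(g)=\frac{d}{ds}f(ge^{sX})\Big|_{s=0},\qquad
\nabla f=\sum_a(\partial_{X_a}f)X_a,\qquad \Delta=\sum_a\partial_{X_a}^2 .
\end{equation}
We have $\sum_aX_a^2=-\kappa I$, where $\kappa=1$ for ${\rm U}(N)$ and $\kappa=1-N^{-2}$ for ${\rm SU}(N)$. Brownian motion is the process with semigroup $P_t=e^{t\Delta/2}$.

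Let $0<\delta\leq1/4$ and $K\geq1$. We call a probability density $e^F$ on $G$ \emph{$(\delta,K)$-regular} if $F$ extends holomorphically to $\Omega_{6\delta}$ and
\begin{equation}\label{eq:regular}
\|\nabla F(g)\|\leq K,\qquad g\in\Omega_{6\delta}.
\end{equation}
To these constants we associate the time
\begin{equation}\label{eq:t0}
t_0=\min\left\{\frac{\delta}{4K},\frac{\delta^2}{6000}\right\}.
\end{equation}
An edge is called \emph{simple} for $\gamma$ if $\gamma$ traverses it exactly once, counting both directions.

\subsection*{Global behaviour of the eigenvalues}

We do not assume that the empirical eigenvalue distribution converges, or that it concentrates around its mean. Our first result approximates it by a random density whose regularity is uniform in $N$.

\begin{theorem}\label{thm:global}
Let the gauge field have a $(\delta,K)$-regular density, let $\gamma$ have at least $k\geq1$ simple edges, and set $t=kt_0$. On an extension of the probability space, there is a random probability density $\rho_N$ on $\R/2\pi\Z$ with the following properties.
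\begin{itemize}
\item[(i)] For every continuous function $f$ on $\R/2\pi\Z$,
\begin{equation}
\lim_{N\to\infty}\E\,\Big|\frac1N\sum_{j=1}^Nf(\theta_j)-\int f(\theta)\rho_N(\theta)d\theta\Big|=0.
\end{equation}
For given $\delta,K,k$, the convergence is uniform in the lattice, the loop and the law of the field.
\item[(ii)] We have $|\rho_N(\theta)-\rho_N(\theta')|\leq C|\theta-\theta'|^{1/3}$, with $C$ depending only on $t$. If $\rho_N(\theta)\geq\epsilon>0$, then $\rho_N$ extends to a bounded holomorphic function on a disc around $\theta$, with radius and bound depending only on $t$ and $\epsilon$.
\item[(iii)] If $t\geq8$, then $|2\pi\rho_N(\theta)-1|\leq3e^{-t/4}$ for all $\theta$.
\end{itemize}
\end{theorem}

The exponent in (ii) is that of the Durhuus--Olesen cusp, so no sharper singularity can occur in any dimension. Part (iii) is a counterpart, for the whole density, of the perimeter bound of Simon and Yaffe \cite{SimonYaffe} for the trace.

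\subsection*{Local behaviour of the eigenvalues}

Write $R_m$ for the $m$-point correlation function of $\theta_1,\ldots,\theta_N$, conditionally on $\rho_N$. The following is our main result.

\begin{theorem}\label{thm:local}
Under the conditions of Theorem \ref{thm:global}, fix $m\geq1$ and $\epsilon,L>0$. There is a version of $R_m$ such that, as $N\to\infty$,
\begin{multline}\label{eq:sine}
\frac{1}{(N\rho_N(\theta))^m}R_m\left(\theta+\frac{x_1}{N\rho_N(\theta)},\ldots,\theta+\frac{x_m}{N\rho_N(\theta)}\right)\\
=\det\left[\frac{\sin\pi(x_i-x_j)}{\pi(x_i-x_j)}\right]_{i,j=1}^m+\Or(N^{-1/2})
\end{multline}
for all $\theta$ with $\rho_N(\theta)\geq\epsilon$ and all $x_1,\ldots,x_m\in[-L,L]$. The error bound is deterministic and depends only on $\delta,K,k,m,\epsilon,L$.
\end{theorem}

Both theorems rest on the next lemma, which says that the heat equation can be solved backwards from a regular density, for a time independent of $N$, up to an exponentially small error.

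\begin{lemma}\label{lem:main}
Let $e^F$ be a $(\delta,K)$-regular density on $G=G_N^k$. There is a positive probability density $q$ on $G$ such that
\begin{equation}\label{eq:factor}
\sup_{U\in G}\big|F(U)-\log P_{t_0}q(U)\big|\leq Ce^{-N/4},
\end{equation}
where $C$ depends only on $\delta,K,k$.
\end{lemma}

\begin{remark}
That a Gaussian component produces sine kernel statistics goes back to Johansson \cite{Johansson}; see also \cite{Shcherbina,ClaeysNeuschelVenker}. The idea of creating such a component by an approximate reversal of the heat flow is due to Erd\H{o}s, P\'ech\'e, Ram\'irez, Schlein and Yau \cite{EPRSY}. They work with independent entries and with a time which tends to $0$ as a power of $N$. Since $t_0$ is fixed in Lemma \ref{lem:main}, we need no local law, and no information at all about $q$.
\end{remark}

\begin{remark}
Some condition on $\gamma$ is necessary. For a simple loop traversed twice, the spectrum at $\beta=0$ is a superposition of two independent circular ensembles when $G_N={\rm U}(N)$ \cite{Rains}. We do not treat loops without a simple edge. We also make no claim about points where the density vanishes, so the conjecture of \cite{NN1,NN2} on the critical point itself is not settled here.
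\end{remark}

\section{Examples}

\subsection{The Wilson action}

In the following statement, the lattice and the loop may depend on $N$ in any way. We write $\mu_N=\frac1N\sum_j\delta_{\theta_j}$.

\begin{theorem}\label{thm:wilson}
Let $d\geq2$ and $\beta\in\R$. The measure \eqref{eq:YM} is $(\delta,K)$-regular with $\delta=1/24$ and $K=1+11d|\beta|$. If $\gamma$ has a simple edge, then Theorems \ref{thm:global} and \ref{thm:local} apply, and we have the following.
\begin{itemize}
\item[(i)] {\bf (Limiting densities)} Every subsequential limit in law of $\mu_N$ almost surely has a density which is $1/3$-H\"older continuous, and real analytic where it is positive.
\item[(ii)] {\bf (Fixed angle)} If $\mu_N$ converges in probability to a deterministic measure $\rho(\theta)d\theta$ and if $\rho(\theta)>0$, then the points $N\rho(\theta)(\theta_j-\theta)$, with $\theta_j-\theta\in(-\pi,\pi]$, converge in law to the sine process.
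\item[(iii)] {\bf (Long loops)} If $\gamma$ has at least $k=\lceil8/t_0\rceil$ simple edges, then \eqref{eq:sine} holds uniformly on the whole circle.
\end{itemize}
\end{theorem}

By \eqref{eq:t0}, the number of edges required in (iii) is at most an absolute constant times $1+d|\beta|$.

\subsection{Gauge fields with massive quarks}

The staggered Dirac operator $\mathsf D(U)$ acts on $\bigoplus_{x\in\Lambda}\C^N$. Its non-zero blocks are
\[
\mathsf D_{xy}=\tfrac12\eta_eU_e,\qquad \mathsf D_{yx}=-\tfrac12\eta_eU_e^{-1},\qquad e=(x,y)\in E,
\]
with fixed signs $\eta_e=\pm1$, so that it is anti-Hermitian. The theory with $N_f$ staggered fields of mass $M>0$ is given by
\begin{equation}\label{eq:QCD}
\frac1Ze^{\beta S(U)}\det\big(M^2-\mathsf D(U)^2\big)^{N_f/2}\prod_{e\in E}dU_e.
\end{equation}

\begin{theorem}\label{thm:quarks}
Suppose that $0\leq N_f\leq\nu N$. Then \eqref{eq:QCD} is regular with constants depending only on $d,\beta,M,\nu$, and the conclusions (i)--(iii) of Theorem \ref{thm:wilson} hold for it.
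\end{theorem}

This includes the Veneziano limit, in which $N_f$ is proportional to $N$.

\subsection{Smeared Wilson loops}

The loops studied in \cite{NN1,NN2} are formed from smoothed links. Continuous smearing, also called the Wilson flow \cite{NN1,Luscher}, is the flow $\Phi_\tau$ on $G$ defined by
\begin{equation}\label{eq:flow}
\frac{dV}{d\tau}=V\,\nabla S(V).
\end{equation}

\begin{theorem}\label{thm:smeared}
Let $U$ have the law \eqref{eq:YM} or \eqref{eq:QCD}, and fix $\tau\geq0$. Then the law of $V=\Phi_\tau(U)$ is regular with constants depending only on $d,\beta,M,\nu,\tau$, and the conclusions (i)--(iii) of Theorem \ref{thm:wilson} hold for $V_\gamma$.
\end{theorem}

\subsection*{Outline}

Lemma \ref{lem:main} is proved in Section \ref{sec:lemma}. In Section \ref{sec:theorems}, we use it to reduce Theorems \ref{thm:global} and \ref{thm:local} to a saddle point analysis for Brownian motion started from an arbitrary matrix. The three examples are treated in Section \ref{sec:applications}.

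\section{Proof of Lemma \ref{lem:main}}\label{sec:lemma}

In this section, $\Op(x)$ denotes a quantity bounded by $CN^Cx$, with $C$ depending only on $\delta,K,k$. The function $e^{F_s}$ solves the backward heat equation if
\begin{equation}\label{eq:HJ}
\partial_sF_s=-\mathcal HF_s,\qquad \mathcal Hf=\tfrac12\Delta f+\tfrac12\langle\nabla f,\nabla f\rangle .
\end{equation}
We construct an approximate solution with $F_0=F$ by combining three known ideas. On holomorphic functions, the backward heat flow is a diffusion in the imaginary directions, as in Hall's inversion formula \cite{Hall}. The logarithm of a heat flow is the value of a stochastic control problem \cite{BoueDupuis}. Finally, a forward-backward stochastic equation can be solved by contraction on a short time interval \cite{Antonelli}. Our control will be complex, so that a critical value takes the place of an extremum, and the contraction will be in operator norm.

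Let $(b_a)$ be independent standard Brownian motions on the canonical space, with filtration $(\F_s)$. Set $H_s=i\sum_ab_a(s)X_a$, and define a process in $G^\C$ by
\begin{equation}\label{eq:Gamma}
d\Gamma_s=dH_s\,\Gamma_s+\frac\kappa2\Gamma_s\,ds,\qquad\Gamma_0=I.
\end{equation}
The form $\langle\cdot,\cdot\rangle$ is invariant under conjugation by $G^\C$. Hence, for holomorphic $f$, the drift of $f(\Gamma_sg)$ is $-\frac12\Delta f(\Gamma_sg)$. Let $\sigma$ be the first time at which $\|\Gamma_s-I\|=\delta/2$, and put $\widetilde\Gamma_s=\Gamma_{s\wedge\sigma}$. Then $\ell(\widetilde\Gamma_s)\leq\delta$.

\begin{lemma}\label{lem:noise}
We have $\Prob(\sigma\leq t_0)\leq ke^{-N}$.
\end{lemma}

\begin{proof}
Up to time $\sigma$ we have $\|\Gamma_s\|\leq2$, so the drift in \eqref{eq:Gamma} contributes at most $t_0\leq\delta/4$ in norm. If $\sigma\leq t_0$, one of the $k$ blocks $Q$ of $\int_0^{t_0\wedge\sigma}dH_s\,\Gamma_s$ therefore has norm at least $\delta/4$. Take a $1/4$-net of the unit sphere of $\C^N$ with at most $9^{2N}$ points. Then $\re u^*Qv\geq\delta/8$ for some $u,v$ in the net. The matrices $\sqrt NX_a$ are orthonormal for the Hilbert--Schmidt product, so for fixed $u,v$ this real martingale has quadratic variation at most $4t_0/N$. The exponential martingale inequality gives
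\[
\Prob(\sigma\leq t_0)\leq k\,9^{4N}\exp\left(-\frac{N\delta^2}{512\,t_0}\right)\leq ke^{-N}.\qedhere
\]
\end{proof}

Fix $s\in[0,t_0]$, and let $\mathcal B$ be the closed ball of radius $K$ in $L^\infty(\F_s;\g^\C)$, where $\g^\C$ carries the operator norm. To $\Xi\in\mathcal B$ we associate a continuous martingale $v$ and a process $T$ in $G^\C$ by
\begin{equation}\label{eq:control}
v_r=\E[\Xi\,|\,\F_r],\qquad \frac{dT_r}{dr}=-T_rv_r,\qquad T_0=I,\qquad 0\leq r\leq s.
\end{equation}
Since $\|v_r\|\leq K$, we have $\ell(T_r^{-1}T_{r'})\leq Kt_0\leq\delta/4$. If $\Xi$ depends on a parameter and a dot denotes the derivative with respect to it, then
\begin{equation}\label{eq:variation}
\dot T_sT_s^{-1}=-\int_0^sT_r\dot v_rT_r^{-1}dr .
\end{equation}

\begin{lemma}\label{lem:fixed}
Let $A$ be an $\F_s$-measurable element of $G^\C$ with $\ell(A)\leq4\delta$. There is a unique $\Xi\in\mathcal B$ such that
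\begin{equation}\label{eq:fixed}
\Xi=\nabla F(AT_s).
\end{equation}
The corresponding value
\begin{equation}\label{eq:value}
\mathcal V_s(A)=\E\left[F(AT_s)+\frac12\int_0^s\langle v_r,v_r\rangle dr\right]
\end{equation}
satisfies $\mathcal V_s(A)-\mathcal V_s(A')=\Op(\Prob(A\neq A'))$ for any two such elements $A,A'$.
\end{lemma}

\begin{proof}
Cauchy's estimate and \eqref{eq:regular} give $\|\partial_X\nabla F\|\leq K\|X\|/\delta$ on $\Omega_{5\delta}$. Interpolating linearly between $\Xi,\Xi'\in\mathcal B$ and using \eqref{eq:variation}, we get
\begin{equation}\label{eq:lip}
\|\nabla F(AT_s)-\nabla F(AT'_s)\|\leq\frac{2K}{\delta}\int_0^s\|v_r-v'_r\|dr .
\end{equation}
Conditional expectations contract $L^\infty$ and $L^1$, and $2Ks/\delta\leq1/2$. The right hand side of \eqref{eq:fixed} thus defines a map from $\mathcal B$ to itself with Lipschitz constant $1/2$ in both norms. This proves existence and uniqueness.

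Let $\Xi,\Xi'$ be the fixed points for $A,A'$, and let $p=\Prob(A\neq A')$. Then
\[
\E\|\Xi-\Xi'\|\leq\tfrac12\E\|\Xi-\Xi'\|+2Kp,
\]
so that $\E\|v_r-v_r'\|\leq4Kp$ for all $r$. We have $|\langle X,Y\rangle|\leq kN^2\|X\|\|Y\|$. The integrals in \eqref{eq:value} therefore differ by $\Op(p)$ in mean, and by \eqref{eq:variation} so do $F(AT_s)$ and $F(AT_s')$. Finally, each element of $\Omega_{5\delta}$ is of the form $e^Xe^{iY}$ with $X,Y\in\g$, $\|X\|\leq2\pi$ and $\|Y\|<5\delta$. The oscillation of $F$ on $\Omega_{5\delta}$ is thus $\Op(1)$, and $\E|F(AT'_s)-F(A'T'_s)|=\Op(p)$.
\end{proof}

Our approximate solution of \eqref{eq:HJ} is
\begin{equation}
F_s(g)=\mathcal V_s(\widetilde\Gamma_sg),\qquad g\in\Omega_{3\delta},\quad 0\leq s\leq t_0 .
\end{equation}
Clearly $F_0=F$. The stopping time $\sigma$ does not depend on $g$, and this is why holomorphy is preserved.

\begin{lemma}\label{lem:gradient}
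The function $F_s$ is holomorphic on $\Omega_{3\delta}$ and real on $G$. If $\Xi$ is the fixed point for $A=\widetilde\Gamma_sg$, then $\nabla F_s(g)=\E\,\Xi$. In particular, $\|\nabla F_s\|\leq K$.
\end{lemma}

\begin{proof}
The Picard iterates for \eqref{eq:fixed}, started from $0$, are holomorphic functions of $g$ with values in $L^\infty$, and they converge uniformly. Hence $\Xi$ and $F_s$ are holomorphic in $g$.

Set $\widehat v_r=T_rv_rT_r^{-1}$. By \eqref{eq:control}, the two drift terms in $d\widehat v_r$ cancel, so $\widehat v$ is a bounded martingale. Let a dot denote the derivative $\partial_X$ in the variable $g$. By \eqref{eq:variation} and \eqref{eq:fixed},
\[
\partial_XF_s(g)=\E\left\langle\widehat v_s,\;X-\int_0^sT_r\dot v_rT_r^{-1}dr\right\rangle+\E\int_0^s\langle v_r,\dot v_r\rangle dr .
\]
Conditioning on $\F_r$ gives $\E\langle\widehat v_s,T_r\dot v_rT_r^{-1}\rangle=\E\langle v_r,\dot v_r\rangle$. The two integrals cancel, and we are left with $\langle\widehat v_0,X\rangle=\langle\E\,\Xi,X\rangle$.

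For the reality, put $\iota(g)=(g^*)^{-1}$. Since $F$ is real on $G$, we have $F(\iota(g))=\overline{F(g)}$ and $\nabla F(\iota(g))=-\nabla F(g)^*$. The fixed point for $\iota(A)$ is therefore $-\Xi^*$, and $\mathcal V_s(\iota(A))=\overline{\mathcal V_s(A)}$. We use this with a cutoff which is invariant under $\iota$. The process $\iota(\Gamma)$ is obtained from $\Gamma$ by the symmetry $b\mapsto-b$, which preserves the Wiener measure and the filtration. From now on we replace $\sigma$ by the minimum of $\sigma$ and its image under this symmetry. This does not affect anything above, except that the bound in Lemma \ref{lem:noise} becomes $2ke^{-N}$. For $g\in G$, the symmetry now maps $\widetilde\Gamma_sg$ to $\iota(\widetilde\Gamma_sg)$, so $F_s(g)$ is real.
\end{proof}

It follows from Lemma \ref{lem:gradient} and Cauchy's estimates that
\begin{equation}\label{eq:derivatives}
\partial_{X_{a_1}}\cdots\partial_{X_{a_j}}F_s=\Op(1)\quad\mbox{on }\Omega_{5\delta/2},\qquad 1\leq j\leq4 .
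\end{equation}

\begin{lemma}\label{lem:step}
For $g\in\Omega_\delta$ and $0\leq s<s+h\leq t_0$,
\begin{equation}\label{eq:step}
F_{s+h}(g)=F_s(g)-h\,\mathcal HF_s(g)+\Op(h^{3/2}+e^{-N}).
\end{equation}
\end{lemma}

\begin{proof}
The process $\Gamma'_r=\Gamma_{h+r}\Gamma_h^{-1}$ solves \eqref{eq:Gamma} with the Brownian increments after time $h$. Let $\widetilde\Gamma'$ be its stopped version, and set $g_0=\widetilde\Gamma_hg$ and $A=\widetilde\Gamma'_sg_0$. Then $A=\widetilde\Gamma_{s+h}g$ outside an event of probability at most $6ke^{-N}$. By Lemma \ref{lem:fixed},
\[
F_{s+h}(g)=\mathcal V_{s+h}(A)+\Op(e^{-N}).
\]

Let $\Xi,v,T$ be associated with $\mathcal V_{s+h}(A)$. Freeze the Brownian path up to time $h$. This fixes $g_1=g_0T_h\in\Omega_{5\delta/2}$. For almost every frozen path, $\Xi$ is a function of the later increments which is bounded by $K$ and satisfies
\[
\Xi=\nabla F\big(\widetilde\Gamma'_s\,g_1\,T_h^{-1}T_{h+s}\big).
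\]
By uniqueness, it is the fixed point which defines $F_s(g_1)$. Together with Lemma \ref{lem:gradient}, this gives
\begin{equation}\label{eq:DPP}
\mathcal V_{s+h}(A)=\E\left[F_s(g_1)+\frac12\int_0^h\langle v_r,v_r\rangle dr\right],\qquad v_h=\nabla F_s(g_1).
\end{equation}

It remains to expand in $h$. By It\^o's formula and \eqref{eq:derivatives}, the functions $\nabla F_s$ and $\Delta F_s$ change by $\Op(h^{1/2})$ in $L^1$ when $g$ is replaced by $\widetilde\Gamma_rg$ with $r\leq h$. Hence
\begin{align*}
\E F_s(g_0)&=F_s(g)-\frac12\E\int_0^{h\wedge\sigma}\Delta F_s(\widetilde\Gamma_rg)dr\\
&=F_s(g)-\frac h2\Delta F_s(g)+\Op(h^{3/2}+e^{-N}).
\end{align*}
Likewise, for $r\leq h$, both $\nabla F_s(g_0T_r)$ and $v_r=\E[\nabla F_s(g_1)|\F_r]$ differ from $\nabla F_s(g)$ by $\Op(h^{1/2})$ in $L^1$. We have
\[
F_s(g_1)-F_s(g_0)=-\int_0^h\langle\nabla F_s(g_0T_r),v_r\rangle dr .
\]
This term and the integral in \eqref{eq:DPP} thus contribute $-\frac h2\langle\nabla F_s(g),\nabla F_s(g)\rangle+\Op(h^{3/2})$ in total, which proves \eqref{eq:step}.
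\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:main}]
Take $n=\lceil e^{2N/3}\rceil$ and $h=t_0/n$, so that the error in \eqref{eq:step} is $\Op(e^{-N})$. Then $F_{s+h}-F_s=\Op(h)$ on $\Omega_\delta$, and Cauchy's estimates give $\mathcal HF_{s+h}-\mathcal HF_s=\Op(h)$ on $G$. With $f=F_{s+h}$, we obtain
\[
F_s=f+h\mathcal Hf+\Op(e^{-N})\quad\mbox{on }G.
\]
By \eqref{eq:derivatives}, the real function $u_r=f+r\mathcal Hf$ satisfies $\partial_ru_r-\mathcal Hu_r=\Op(r)$ for $0\leq r\leq h$. For large $C$, the functions $\exp(u_r\pm CN^Cr^2)$ are therefore a supersolution and a subsolution of the heat equation on the compact manifold $G$. The maximum principle gives $\log P_he^f=u_h+\Op(h^2)$, that is,
\[
P_he^{F_{s+h}}=e^{F_s+\Op(e^{-N})}.
\]
Since $P_h$ preserves inequalities, $n$ iterations yield $P_{t_0}e^{F_{t_0}}=e^{F+\Op(e^{-N/3})}$. In particular, the integral of $e^{F_{t_0}}$ is $e^{\Op(e^{-N/3})}$. Normalizing $e^{F_{t_0}}$, we obtain a density $q$ which satisfies \eqref{eq:factor}.
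\end{proof}

\section{Proofs of Theorem \ref{thm:global} and Theorem \ref{thm:local}}\label{sec:theorems}

\subsection{Reduction to Brownian motion}

Choose $k$ simple edges of $\gamma$, and condition on all the other links. The conditional density $e^F$ of the chosen links $U\in G_N^k$ is again $(\delta,K)$-regular. Let $q$ be given by Lemma \ref{lem:main}. Being constructed by Picard iteration, it depends measurably on the other links. Let $\mathsf p_{t_0}$ be the heat kernel on $G_N^k$. Given the gauge field, sample $Y\in G_N^k$ from the density
\[
\frac{q(Y)\,\mathsf p_{t_0}(Y,U)}{P_{t_0}q(U)},
\]
and let $\mathcal G$ be the $\sigma$-field generated by $Y$ and the other links. By \eqref{eq:factor}, the conditional density of $U$ given $\mathcal G$ is $e^{\Or(e^{-N/4})}\mathsf p_{t_0}(Y,U)$.

Under $\mathsf p_{t_0}(Y,\cdot)$, the chosen links are $B_1Y_1,\ldots,B_kY_k$, where the $B_j$ are independent Brownian motions on $G_N$ at time $t_0$. Each $B_j^{\pm1}$ occurs once in $U_\gamma$. Its law is invariant under inversion and conjugation, so we can move all these factors to the left. We conclude that, given $\mathcal G$, the law of $U_\gamma$ has a density $e^{\Or(e^{-N/4})}$ with respect to the law of
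\begin{equation}\label{eq:BW}
BW .
\end{equation}
Here $B$ is a Brownian motion on $G_N$ at time $t=kt_0$, and $W$ is the loop matrix in which the chosen links are replaced by $Y$. Since $Y$ has a density, $W$ almost surely has distinct eigenvalues $e^{iy_1},\ldots,e^{iy_N}$.

The correlation functions of these two laws agree up to the same factor. We will take for $\rho_N$ a function $\rho$ determined by $W$ and $t$. It is then enough to prove both theorems for \eqref{eq:BW}, uniformly in the deterministic matrix $W$, and to average over $\mathcal G$ given $\rho_N$.

\subsection{The density}

The construction below is the periodic version of Biane's description \cite{Biane} of free convolution with a semicircle law; see also \cite{Zhong}. We prove the properties that we need. Let $\mathcal Y=\{y_j+2\pi l:1\leq j\leq N,\ l\in\Z\}$, and define
\begin{equation}
D(z)=\prod_{j=1}^N\sin\frac{z-y_j}2,\qquad J(z)=\frac{D'(z)}{ND(z)},\qquad \mathcal I(z)=\frac1N\sum_{y\in\mathcal Y}\frac1{|z-y|^2}.
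\end{equation}
The partial fraction expansion of the cotangent gives $J(z)=\frac1N\sum_{y\in\mathcal Y}(z-y)^{-1}$, summed symmetrically. In particular, $\im J(z)=-\mathcal I(z)\im z$. For $\eta>0$,
\begin{equation}\label{eq:poisson}
2\eta\,\mathcal I(u+i\eta)=\frac1N\sum_{j=1}^N\frac{\sinh\eta}{\cosh\eta-\cos(u-y_j)}\in\left[\tanh\frac\eta2,\coth\frac\eta2\right].
\end{equation}
The function $\mathcal I(u+i\eta)$ is strictly decreasing in $\eta\geq0$. For $u\in\R$, we set
\begin{gather*}
b(u)=\min\{\eta\geq0:\mathcal I(u+i\eta)\leq1/t\},\\
w(u)=u+ib(u),\qquad \psi(u)=w(u)+tJ(w(u)).
\end{gather*}
The function $b$ is continuous, $2\pi$-periodic and positive on $\mathcal Y$. By \eqref{eq:poisson}, it is bounded in terms of $t$. The function $\psi$ is real and continuous, and $\psi(u+2\pi)=\psi(u)+2\pi$.

For fixed $\eta>0$, \eqref{eq:poisson} is a non-constant rational function of $e^{iu}$ of degree at most $2N$. Hence $b$ takes each positive value at most $2N$ times in a period. By Banach's indicatrix formula, one period of the curve $w$ has length $\Or(N)$.

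\begin{lemma}\label{lem:psi}
The function $\psi$ is strictly increasing. There is $c>0$, depending only on $t$, such that
\begin{equation}\label{eq:psi}
|\psi(u_1)-\psi(u_2)|\geq c\,|w_1-w_2|\,|w_1-\overline{w_2}|^2,\qquad |u_1-u_2|\leq2\pi,
\end{equation}
where $w_j=w(u_j)$.
\end{lemma}

\begin{proof}
For $u_1\neq u_2$, we have $\psi(u_1)-\psi(u_2)=(w_1-w_2)\lambda$, where
\[
\lambda=1-\frac tN\sum_{y\in\mathcal Y}\frac1{(w_1-y)(w_2-y)} .
\]
Since $t\,\mathcal I(w_j)\leq1$,
\begin{align*}
\re\lambda&\geq\frac t{2N}\sum_{y\in\mathcal Y}\left|\frac1{w_1-y}-\frac1{\overline{w_2}-y}\right|^2\\
&=\frac{t|w_1-\overline{w_2}|^2}{2N}\sum_{y\in\mathcal Y}\frac1{|w_1-y|^2|w_2-y|^2}>0 .
\end{align*}
Monotonicity follows from $u_1-u_2=(\psi(u_1)-\psi(u_2))\re(1/\lambda)$. Keeping only the $N$ points of $\mathcal Y$ in $(u_1-\pi,u_1+\pi]$, we obtain \eqref{eq:psi}.
\end{proof}

We now define the periodic function $\rho$ by
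\begin{equation}\label{eq:rho}
\rho(\psi(u))=\frac{b(u)}{\pi t}.
\end{equation}
It is a probability density. Indeed, $b=-t\im J(w)$, the function $J$ is periodic, and $J(z)\to-i/2$ as $\im z\to+\infty$. Integrating over one period and moving the contour upwards, we find
\[
\int b\,d\psi=-t\im\int J(w)\big(1+tJ'(w)\big)dw=-t\im\int J(w)dw=\pi t .
\]

\begin{proof}[Proof of Theorem \ref{thm:global}, parts (ii) and (iii)]
The right hand side of \eqref{eq:psi} is at least $c|w_1-w_2|^3$. Thus $w\circ\psi^{-1}$, and with it $\rho$, satisfies the H\"older bound on each period. At a point $w=w(u)$ where $b(u)$ is bounded below by a positive constant, we have $t\,\mathcal I(w)=1$ and therefore
\begin{equation}\label{eq:nondeg}
\re\big(1+tJ'(w)\big)=\frac{2t\,b(u)^2}N\sum_{y\in\mathcal Y}\frac1{|w-y|^4}\geq c>0,\qquad |1+tJ'(w)|\leq2 .
\end{equation}
Moreover, $J$ is bounded on the disc of radius $b(u)/2$ around $w$. So $z\mapsto z+tJ(z)$ has a holomorphic inverse $\omega$ on a disc of fixed radius around $\psi(u)$, and $\omega=w\circ\psi^{-1}$ at its real points. The required extension of $\rho$ is $\big(\omega(\theta)-\overline{\omega(\bar\theta)}\big)/(2\pi it)$.

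If $t\geq8$, then \eqref{eq:poisson} gives $\mathcal I(u+it/4)\geq2\tanh(1)/t>1/t$, so $b>t/4$ everywhere. Hence $2\pi\rho(\psi(u))=2b(u)\mathcal I(w(u))$ lies between $\tanh(t/8)$ and $\coth(t/8)$. This implies (iii).
\end{proof}

\subsection{Proof of Theorem \ref{thm:local}: the unitary group}

Let $G_N={\rm U}(N)$, $s=t/N$ and $n_j=\frac{N+1}2-j$. The character with highest weight $\lambda$ is an eigenfunction of $-\Delta$ with eigenvalue $\frac1N\sum_j((\lambda_j+n_j)^2-n_j^2)$. We expand the heat kernel in characters and use Weyl's formulas and the Cauchy--Binet identity. This shows that the eigenangles of \eqref{eq:BW} have a joint density proportional to
\begin{equation}\label{eq:jpdf}
\det\big[e^{in_j\theta_l}\big]_{j,l=1}^N\,\det\big[\vartheta(\theta_l-y_j)\big]_{j,l=1}^N,
\end{equation}
as in \cite{HobsonWerner}. Here, with $\varphi(x)=(2\pi s)^{-1/2}e^{-x^2/2s}$,
\begin{equation}\label{eq:theta}
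\vartheta(x)=\frac1{2\pi}\sum_{n\in\Z+\frac{N-1}2}e^{-sn^2/2+inx}=\sum_{l\in\Z}(-1)^{(N-1)l}\varphi(x-2\pi l).
\end{equation}
Define, for any real $a$,
\begin{gather*}
L_j(z)=\frac{D(z)}{2D'(y_j)\sin\frac{z-y_j}2},\\
Q_j(x)=\frac1{i\sqrt{2\pi s}}\int_{a+i\R}L_j(z)e^{(z-x)^2/2s}dz .
\end{gather*}
The functions $L_j$ lie in the span of the $e^{in_lz}$, and $L_j(y_l)=\delta_{jl}$. The integral multiplies $e^{inx}$ by $e^{sn^2/2}$, while convolution with $\vartheta$ multiplies it by $e^{-sn^2/2}$. Therefore $\int_0^{2\pi}Q_j(x)\vartheta(x-y_l)dx=\delta_{jl}$. By the theory of biorthogonal ensembles \cite{Borodin}, the correlation functions of \eqref{eq:jpdf} are the determinants of the kernel
\begin{equation}\label{eq:kernel}
\mathcal K(x,x')=\sum_{j=1}^NQ_j(x)\vartheta(x'-y_j).
\end{equation}
This kernel is known \cite{Katori}. It is the circular form of the kernel for sums with a GUE matrix \cite{Johansson,ClaeysKuijlaarsWang}. We estimate it at complex arguments, which will be needed for ${\rm SU}(N)$. The contours are periodic versions of those in \cite{Shcherbina,ClaeysNeuschelVenker}.

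\begin{lemma}\label{lem:kernel}
Suppose that $\rho(\theta)\geq\epsilon$. There is a nowhere vanishing function $\chi$ such that, for $|\re\xi|,|\re\xi'|\leq L$ and $\im\xi=\im\xi'=y\in\R$,
\begin{multline}\label{eq:kernelasymp}
\frac{\chi(\xi)}{N\chi(\xi')}\mathcal K\left(\theta+\frac\xi N,\theta+\frac{\xi'}N\right)\\
=\frac{\sin\pi\rho(\theta)(\xi-\xi')}{\pi(\xi-\xi')}+\Or\left(N^{-1/2}e^{C|y|+Cy^2/N}\right)
\end{multline}
as $N\to\infty$. The constants depend only on $t,\epsilon,L$.
\end{lemma}

\begin{proof}
Put $a=\psi^{-1}(\theta)$, $b_0=b(a)=\pi t\rho(\theta)$ and $z_0=a+ib_0$. Let $\Sigma$ consist of the curve $w(u)$, oriented from right to left, and its complex conjugate, oriented from left to right. This contour encloses $\mathcal Y$. For $z=a+i\eta$ with $|\eta|\neq b_0$, the residue theorem and \eqref{eq:theta} give
\[
\sum_{j=1}^NL_j(z)\vartheta(x'-y_j)=\frac1{2\pi i}\int_\Sigma\frac{D(z)}{D(w)}\frac{\varphi(x'-w)}{2\sin\frac{z-w}2}dw+\mathbf 1_{|\eta|<b_0}\vartheta(x'-z).
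\]
The last term compensates for the poles $w=z+2\pi l$. Let
\[
f(z)=\frac{(z-\theta)^2}{2t}+\frac1N\log D(z),\qquad \chi(\xi)=\exp\left(\frac{\xi(a-\theta)}t-\frac{\xi^2}{2tN}\right).
\]
Only the single-valued functions $e^{Nf}$, $\re f$ and $f'$ will be used. The left hand side of \eqref{eq:kernelasymp} equals
\begin{multline}\label{eq:double}
\sum_{l\in\Z}\frac{(-1)^{l}}{2\pi it}\int_{\overline{z_0}}^{z_0}e^{N(f(z)-f(z+2\pi l))}e^{(\xi'(z+2\pi l-a)-\xi(z-a))/t}dz\\
+\frac1{(2\pi i)^2t}\int_{a+i\R}dz\int_\Sigma dw\;e^{N(f(z)-f(w))}\frac{e^{(\xi'(w-a)-\xi(z-a))/t}}{2\sin\frac{z-w}2}.
\end{multline}
The term $l=0$ is exactly the sine kernel in \eqref{eq:kernelasymp}. To bound the other terms, we estimate $\re f$ on the two contours. Note that it is symmetric under complex conjugation.

On the vertical line, using $\mathcal I(z_0)=1/t$, we have
\[
\frac{d}{d\eta}\re f(a+i\eta)=\eta\left(\mathcal I(a+i\eta)-\frac1t\right)=\frac{\eta(b_0^2-\eta^2)}N\sum_{v\in\mathcal Y}\frac1{|a+i\eta-v|^2|z_0-v|^2}.
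\]
The last sum is at least $N(\pi^2+\eta^2)^{-1}(\pi^2+b_0^2)^{-1}$. Integrating, we get
\begin{equation}\label{eq:vertical}
\re f(a+i\eta)-\re f(z_0)\leq-c(|\eta|-b_0)^2,\qquad\eta\in\R .
\end{equation}
On the curve, $f'(w(u))=(\psi(u)-\theta)/t$ is real, so it is also the derivative of $\re f(w(u))$ with respect to $u$. By Lemma \ref{lem:psi}, it has the sign of $u-a$. Since $|w(u)-\overline{z_0}|\geq b_0$, its modulus is at least $c\min\{|u-a|,1\}$. Hence
\begin{equation}\label{eq:horizontal}
\re f(w(u))-\re f(z_0)\geq c\min\{|u-a|^2,|u-a|\},\qquad u\in\R .
\end{equation}

On the line $\re z=a$, the real part of $f(z)-f(z+2\pi l)$ is constant. By \eqref{eq:horizontal}, it is at most $-c|l|$. The terms $l\neq0$ in \eqref{eq:double} thus add up to $\Or(e^{-cN})$.

In the double integral, write $z=a+i\eta$, $r=\re w-a$ and $r'=|\eta|-b_0$. The factor containing $\xi$ and $\xi'$ is bounded by $e^{C|r|+C|y|(1+|r'|)}$. By \eqref{eq:vertical} and \eqref{eq:horizontal}, for large $N$ and with a smaller $c$, the integrand is bounded by
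\[
Ce^{C|y|+Cy^2/N}\,\frac{\exp\big(-cN(r'^2+\min\{r^2,|r|\})\big)}{|\sin\frac{z-w}2|}.
\]
Where $b(u)\geq b_0/2$, differentiating the relation $\im\psi=0$ and using \eqref{eq:nondeg} gives $|b'(u)|\leq C$. There is thus a constant $r_0\in(0,1)$ such that $|b'|\leq C$ within distance $r_0$ of $a+2\pi\Z$. If $|r-2\pi l|\leq r_0$, it follows that $|dw|\leq C\,dr$ and
\[
\left|\sin\frac{z-w}2\right|\geq c\min\{1,|r-2\pi l|+|r'|\}.
\]
Apart from the factor $e^{C|y|+Cy^2/N}$, the part with $l=0$ contributes $\Or(N^{-1/2})$, as one sees by rescaling $r$ and $r'$ by $N^{-1/2}$. The parts with $l\neq0$ contribute $\Or(e^{-cN})$ in total. On the rest of $\Sigma$, the sine is bounded below and each period has length $\Or(N)$, so the contribution is $\Or(Ne^{-cN})$.
\end{proof}

The function $\chi$ cancels in determinants. Lemma \ref{lem:kernel}, with $y=0$ and with $L/\epsilon$ in place of $L$, therefore proves Theorem \ref{thm:local} for ${\rm U}(N)$.

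\subsection{Proof of Theorem \ref{thm:local}: the special unitary group}

The matrix $iI/N$ is a unit vector in $\mathfrak u(N)$, orthogonal to $\mathfrak{su}(N)$. Hence Brownian motion on ${\rm U}(N)$ at time $t$ is Brownian motion on ${\rm SU}(N)$ multiplied by $e^{i\zeta\sqrt t/N}$, where $\zeta$ is an independent standard Gaussian. Let $R_m^{\rm U}$ and $R_m^{\rm SU}$ be the correlation measures of \eqref{eq:BW} in the two cases, for the same matrix $W$. The Fourier coefficient of $R_m^{\rm U}$ at $(l_1,\ldots,l_m)\in\Z^m$ is that of $R_m^{\rm SU}$ multiplied by
\begin{equation}\label{eq:multiplier}
\exp\left(-\frac{t(l_1+\cdots+l_m)^2}{2N^2}\right).
\end{equation}

By \eqref{eq:kernel}, $R_m^{\rm U}$ is an entire function, periodic in each variable. The $Q_j$ are trigonometric polynomials, and $|\vartheta(x+i\eta)|\leq C_Ne^{\eta^2/2s}$. If all the variables are shifted by $i\zeta\sqrt t/N$, then $R_m^{\rm U}$ is therefore bounded by $C_Ne^{C_N|\zeta|+m\zeta^2/2N}$, which has finite expectation for $N>m$. Averaging over this shift divides the Fourier coefficients by \eqref{eq:multiplier}. It follows that $R_m^{\rm SU}$ has the continuous density
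\begin{equation}
R_m^{\rm SU}(x_1,\ldots,x_m)=\E\,R_m^{\rm U}\left(x_1+\frac{i\zeta\sqrt t}N,\ldots,x_m+\frac{i\zeta\sqrt t}N\right).
\end{equation}
We now apply Lemma \ref{lem:kernel} with $y=\zeta\sqrt t$. The main term does not depend on $\zeta$, and $\E\,e^{C|\zeta|+C\zeta^2/N}$ is bounded for large $N$. This completes the proof of Theorem \ref{thm:local}.

\begin{proof}[Proof of Theorem \ref{thm:global}, part (i)]
We work with \eqref{eq:BW}, for either group. Both $R_1/N$ and $\rho$ are probability densities, and they differ by $\Or(N^{-1/2})$ where $\rho\geq\epsilon$. Therefore
\[
\int\left|\frac{R_1}N-\rho\right|d\theta=2\int\left(\rho-\frac{R_1}N\right)_+d\theta\leq4\pi\epsilon+\Or(N^{-1/2}).
\]
As $\epsilon$ is arbitrary, the left hand side tends to $0$ uniformly in $W$.

Since $G_N$ has non-negative Ricci curvature, the Poincar\'e inequality
\[
{\rm Var}\,\phi(B)\leq t\,\E\sum_a|\partial_{X_a}\phi(B)|^2
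\]
holds for smooth $\phi$ \cite[Section 4.7]{BGL}. For $\phi(B)=\frac1N\Tr(BW)^n$, the right hand side is at most $tn^2/N^2$. This proves (i) for trigonometric polynomials, and the general case follows by uniform approximation.
\end{proof}

\section{Proofs of applications}\label{sec:applications}

We verify \eqref{eq:regular} in a dual form. Removing the traces of the blocks of a matrix at most doubles its trace norm. Hence, for both groups, a bound
\begin{equation}\label{eq:dual}
|\partial_XF(g)|\leq K'N\|X\|_1,\qquad X\in\g^\C,
\end{equation}
implies $\|\nabla F(g)\|\leq2K'$. We will also use that, if $g\in\Omega_r$ has unitary polar part $U$, then $U\in G$ and $\|g^{\pm1}-U^{\pm1}\|\leq e^r-1$.

\subsection{Proof of Theorem \ref{thm:wilson}}

The action extends to $G^\C$ as $S(g)=\frac N2\sum_p(\Tr g_p+\Tr g_p^{-1})$. Each edge lies in at most $2(d-1)$ plaquettes, so
\begin{equation}\label{eq:Sbound}
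|\partial_XS(g)|\leq2(d-1)e^{4r}N\|X\|_1,\qquad g\in\Omega_r .
\end{equation}
Taking $r=1/4$ and using $4e<11$, we obtain the stated constants. The rest of the proof uses only regularity.

Let $\mathcal C$ be the uniform closure of the set of probability densities which satisfy Theorem \ref{thm:global} (ii). It is compact by the Arzel\`a--Ascoli theorem. Its elements are $1/3$-H\"older continuous and, by Montel's theorem, analytic where they are positive. By Theorem \ref{thm:global} (i), every limit in law of $\mu_N$ is carried by $\mathcal C$. This proves (i).

On $\mathcal C$, weak and uniform convergence coincide. In the situation of (ii), it follows that $\rho_N(\theta)\to\rho(\theta)$ in probability. The sine process is determined by its correlation functions. By Theorem \ref{thm:local} and the method of moments, the conditional law of the points $N\rho_N(\theta)(\theta_j-\theta)$ therefore converges to it, uniformly on the event $\rho_N(\theta)\geq\rho(\theta)/2$. This proves (ii).

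Finally, if $kt_0\geq8$, then $\rho_N\geq1/(4\pi)$ by Theorem \ref{thm:global} (iii), which gives (iii).

\subsection{Proof of Theorem \ref{thm:quarks}}

Choose $r\leq1/4$ with $d(e^r-1)\leq M/2$. If $g\in\Omega_r$ has unitary part $U$, then $\|\mathsf D(g)-\mathsf D(U)\|\leq M/2$. The numerical ranges of $M\pm\mathsf D(g)$ thus lie in the half plane $\re z\geq M/2$, and their inverses have norm at most $2/M$. With principal branches, the function
\[
\frac{N_f}2\Tr\big(\log(M+\mathsf D(g))+\log(M-\mathsf D(g))\big)
\]
is a holomorphic extension of the logarithm of the determinant factor in \eqref{eq:QCD}. Since $\|\partial_X\mathsf D(g)\|_1\leq e^r\|X\|_1$, its derivative $\partial_X$ is bounded by $2e^r\nu M^{-1}N\|X\|_1$. Together with \eqref{eq:Sbound}, this gives \eqref{eq:dual}. The conclusions follow as in the previous subsection.

\subsection{Proof of Theorem \ref{thm:smeared}}

Let $e^F$ be the density of $U$, and let $r\leq1/4$ be such that \eqref{eq:dual} holds on $\Omega_r$. Each plaquette has four distinct edges, so $\Delta S=-4\kappa S$. As observed in \cite{Luscher}, Liouville's formula then shows that $\Phi_\tau(U)$ has the density $e^{F^\tau}$, where
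\begin{equation}\label{eq:Ftau}
F^\tau(V)=F(\Phi_{-\tau}(V))+4\kappa\int_0^\tau S(\Phi_{-s}(V))ds .
\end{equation}

Each block of the vector field $g\nabla S(g)$ is a bounded sum of words of bounded length in the neighbouring links and their inverses. For ${\rm SU}(N)$, some of these words are multiplied by the normalized trace of another such word. Suppose that $\|g-U'\|\leq1/2$ for some $U'\in G$. Then block $e$ of the differential of this vector field, applied to a tangent vector $Z$, is a sum of terms of the form
\[
AZ_{e'}B\qquad\mbox{or}\qquad\frac1N\Tr(AZ_{e'})B .
\]
The norms of $A$ and $B$, and the number of terms which involve any given $e$ or $e'$, are bounded in terms of $d$. Each of these maps has norm at most $\|A\|\|B\|$, for the operator norm as well as for the trace norm. The differential is therefore bounded by a constant $C_d$ for both $\|\cdot\|$ and $\|\cdot\|_1$, independently of $N$ and $\Lambda$.

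Choose $r'>0$ with $(e^{r'}-1)e^{C_d\tau}\leq r/4$, and let $g\in\Omega_{r'}$ have unitary part $V$. By Gronwall's inequality in operator norm, $\Phi_{-s}(g)$ exists for $0\leq s\leq\tau$ and stays within distance $r/4$ of $\Phi_{-s}(V)\in G$. In particular, it lies in $\Omega_r$, and it depends holomorphically on $g$. By Gronwall's inequality in trace norm, the differential of $\Phi_{-s}$ maps $gX$ to $\Phi_{-s}(g)X'$ with
\[
\|X'\|_1\leq2e^{C_d\tau}\|X\|_1 .
\]
It follows from \eqref{eq:Sbound} and \eqref{eq:Ftau} that $F^\tau$ is holomorphic on $\Omega_{r'}$ and satisfies \eqref{eq:dual} there, with a constant depending only on $d,\beta,M,\nu,\tau$. The law of $\Phi_\tau(U)$ is thus regular, and the conclusions follow as before.

\end{document}
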